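# One tile suffices: undecidability of tiling the plane and of tiling a rectangle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is undecidable whether a single finite union of unit squares tiles the plane by congruent copies, with or without reflections. The same holds for two tiles under translations alone. These tiles are connected, although their interiors are not. We also prove that it is undecidable whether a single, possibly disconnected, tile tiles some rectangle, tiles a quadrant, or is a rep-tile.

## 1. Introduction

A *cell* is a closed unit square with integer vertices. A *tile* is a nonempty finite union of cells, or equivalently a finite subset of $\mathbb Z^2$. It is *connected* if it is connected as a subset of the plane, so cells may be joined at corners. A *tiling* is a covering by copies with disjoint interiors. It is a *grid tiling* if every copy is a union of cells.

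### Previous results

Berger [1] proved that tiling the plane with Wang tiles is undecidable, and Golomb [6] transferred this to polyominoes. Much later work aims to reduce the number of tiles.

- **With rotations.** Undecidability is known for five polyominoes (Ollinger [14]), three polygons (Demaine and Langerman [3]), three polyominoes (Kim [10]) and two polygons (Stade [16]). It is also known for two possibly disconnected polyominoes (MIT–ULB CompGeom Group [12]).
- **With translations only.** The record is three possibly disconnected tiles [12]. One tile is decidable (Bhattacharya [2]).
- **With one tile.** Undecidability is known in $\mathbb Z^2\times G_0$, where the finite abelian group $G_0$ is part of the input (Greenfeld and Tao [8]), and in dimension three (Demaine and Langerman [4]).
- **For rectangles.** Yang [17] proved that it is undecidable whether a set of polyominoes tiles some rectangle. He sketched a proof for 19 tiles and left the case of one tile open.

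Demaine and Langerman [4] tabulate the problem for possibly disconnected tiles, by dimension and number of tiles. Exactly two entries are open: one tile in the plane with rotations, and two tiles in the plane with translations. We settle both.

### New results

**Theorem 1.** *From a finite set $\mathcal W$ of Wang tiles one can compute connected tiles $T,T_1,T_2$ for which the following are equivalent.*

1. *$\mathcal W$ tiles the plane.*
2. *$T$ has a grid tiling of the plane using translations and rotations.*
3. *$T$ tiles the plane using arbitrary isometries.*
4. *$T_1,T_2$ tile the plane by integer translations.*
5. *$T_1,T_2$ tile the plane by real translations.*

**Theorem 2.** *From $\mathcal W$ one can compute a tile whose congruent copies*

1. *tile some rectangle if and only if $\mathcal W$ has a doubly periodic tiling;*
2. *tile a quadrant if and only if $\mathcal W$ tiles the plane.*

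Gurevich and Koryakov [9] strengthened Berger's theorem as follows. No decidable class of Wang sets contains all those with a doubly periodic tiling and none of those with no tiling.

**Corollary 3.** *It is undecidable whether two connected tiles tile the plane by translations. It is undecidable whether one connected tile tiles the plane, whether or not reflections are allowed. For one tile, with reflections allowed, each of the following is undecidable: tiling some rectangle, tiling some half-strip, tiling a quadrant, and being a rep-tile (tiling an enlarged copy of itself).*

*Proof.* The first two claims follow from Theorem 1. For the rest, it suffices to show that each property follows from tiling a rectangle and implies tiling a quadrant. This is clear for half-strips. A tile that tiles an integer rectangle tiles a square, and hence an enlargement of itself. A rep-tile tiles arbitrarily large enlargements of itself, and compactness at a convex corner gives a tiling of a quadrant. ∎

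Two further consequences follow, since otherwise exhaustive search would decide these problems. Some pair of tiles tiles $\mathbb Z^2$ by translations but has no doubly periodic tiling. Also, the least number of copies of a tile that fill a rectangle, when it exists, has no computable bound in terms of the tile's diameter.

Our tiles have disconnected interiors, and the tile in Theorem 2 is disconnected. We do not settle the corresponding questions for topological disks.

### Sources of ideas

Imposing several tiling equations with one tile comes from Greenfeld and Tao [7]. Geometric keys go back to Golomb [6], and the use of one programmed tile with fillers to Ollinger [14]. Connecting a tile by thin corridors follows Kim [11] in dimension three, and connection through points appears in Socolar and Taylor [15]. Tromino wires appear in Moore and Robson [13], and undecidable crosswords in Fenner [5].

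Sections 2 and 3 prove Theorem 1. Sections 4–6 independently prove Theorem 2. We write $[n]=\{0,\dots,n-1\}$ and $\mathbb N=\{0,1,\dots\}$. Intervals consist of integers. Auxiliary notation is local to each section.

## 2. One tile and a domino on stripes of odd width

Let $D=\{(0,0),(1,0)\}$. Dominoes cannot fill an interval of odd length. We use this to force copies of a second tile $P$ to appear. The horizontal offsets of these copies will encode Wang tiles.

**Proposition 4.** *From $\mathcal W$ one can compute odd integers $k,q>1$, an interval $I$ of $k$ integers, and a finite set $P\subset S:=(I+2k\mathbb Z)\times\mathbb Z$ with the following properties.*

*(a) If $\mathcal W$ tiles the plane, then translates of $P$ and $D$ tile $S$.*

*(b) Let $U\subset\mathbb Z$ be a union of an odd number, at most $k$, of residue classes modulo $2k$. If translates of $P$, $-P$ and $D$ tile $U\times\mathbb Z$, then $\mathcal W$ tiles the plane.*

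*(c) The sets $P$ and $(1,0)-P$ are disjoint. Their union $Y$ is tiled by translates of $D$, and the first coordinate maps $Y$ bijectively onto $\mathbb Z/2q$.*

### 2.1. Wang tilings as constraints on differences

Assume $\mathcal W\ne\varnothing$. Decorate its tiles with a position counter in $(\mathbb Z/3)^2$, so that the nine tiles in each $3\times3$ window of a tiling are distinct. Number the tiles $1,2,\dots$, put $v_t=10^t$, and let $V$ be the set of all $v_t$.

Let $E=[-2,2]^2\setminus\{0\}$. For $e\in E$, let $A_e$ be the set of differences $v_{t'}-v_t$ with $t\ne t'$. When $e=(1,0)$ or $(0,1)$, require also that $t'$ may be placed at displacement $e$ from $t$. Consider the conditions

$$x_{z+e}-x_z\in A_e\qquad(e\in E).\tag{1}$$

A Wang tiling $t(z)$ gives the solution $x_z=v_{t(z)}$ on $\mathbb Z^2$.

**Lemma 5.** *If (1) has an integer solution on $\mathbb N^2$, then $\mathcal W$ tiles the plane.*

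*Proof.* Fix a $3\times3$ window and a point $z_0$ in it. For each other point $z$ of the window, write $x_z-x_{z_0}=v_{b_z}-v_{a_z}$. The difference of two such numbers again has the form $v_{t'}-v_t\ne0$. So any two of the pairs $(a_z,b_z)$ agree in exactly one coordinate. It follows that they all have the same first coordinate or all have the same second coordinate.

The nine values in the window are therefore distinct and lie in a set $c+V$ or $c-V$. Two different sets of these forms share at most two points, whereas adjacent windows share six. Hence $x_z=c+\varepsilon v_{t(z)}$ throughout $\mathbb N^2$, with $c$ and $\varepsilon=\pm1$ fixed. By (1), placing $t(z)$ at $\varepsilon z$ gives a Wang tiling of a quadrant. Compactness gives one of the plane. ∎

### 2.2. Construction of $P$

Put $R=\max V$ and $B=100R$. Assign to the 24 vectors $e\in E$ distinct numbers $g_e\in\{4R,8R,\dots,96R\}$. A *test* is a pair $(e,d)$ with $e\in E$, $d$ even, $|d|\le B$ and $d\notin A_e$. Assign to the tests distinct positive multiples $u(e,d)$ of $4B$. Set

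$$C=2B+\max u,\qquad N=27+2\cdot\#\{\text{tests}\},\qquad \delta=C+(N+3)R,\qquad\lambda=60\delta.$$

Choose a prime $k>10^4\delta$, and put

$$q=k-\delta,\qquad a=R-k+1,\qquad I=[a,R].$$

Then $q$ is odd and coprime to $k$, and $a$ is even. For $z=(z_1,z_2)$ put $\bar z=(2kz_1,\,5z_1+z_2)$. The sets $(I\times\{0\})+\bar z$ partition $S$.

Identify intervals with subsets of the horizontal axis, and write $D_u=D-(\lambda+u,0)$. Let $P_0$ consist of the following $N$ horizontal bars:

- the *token* $[-\lambda,0]$;
- for each $e\in E$, a *guard* $D_{g_e}+\bar e$;
- for each test $(e,d)$, the dominoes $D_u$ and $D_{u-d}+\bar e$, where $u=u(e,d)$;
- two *sentinels*, $[a,a+20\delta)+\overline{(1,0)}$ and $[a+20\delta+R,a+40\delta+R)+\overline{(0,1)}$.

Every bar starts at an even abscissa. Only the token has odd length.

Put $Y_0=P_0\cup((1,0)-P_0)$ and $\pi(x,y)=x+300\delta y\bmod 2q$. The union is disjoint: in the row of $\bar e$, including $e=0$, the first set has $x\le2ke_1$ and the second has $x>2ke_1$.

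The map $\pi$ is injective on $Y_0$. Indeed, each row of $Y_0$ has diameter less than $2q$. All abscissas are within $100\delta$ of a multiple of $q$, and all ordinates lie in $[-12,12]$. Hence different rows have disjoint images even modulo $q$.

The complement of $\pi(Y_0)$ consists of pairs $\{2j,2j+1\}$ with $j\in\mathbb Z/q$, $j\ne0$. It is invariant under $j\mapsto-j$. The missing pairs with $1\le j\le(q-1)/2$ form at most $N$ arcs.

For each arc, take a *padding bar* of the same length. Lay these bars in $I$ from left to right, starting at $a+40\delta+2R$ and leaving a gap of length $R$ after each. The padding bars and $P_0$ have $q$ points in total, so the last gap ends before

$$a+(q-\lambda-1)+(N+2)R=-\lambda-C.$$

Now translate each padding bar by a multiple of $(2k,0)$ so that $\pi$ maps it onto its arc. This is possible because $\gcd(k,q)=1$ and both start at even positions.

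Let $P$ be $P_0$ together with these bars. Then $\pi$ maps $Y=P\sqcup((1,0)-P)$ bijectively onto $\mathbb Z/2q$. The two tokens in $Y$ form one bar of even length, so $D$ tiles $Y$.

We prove (a) and (b) for this $P$. To obtain (c) as stated, apply afterwards the shear $(x,y)\mapsto(x+\mu y,y)$, where $\mu\equiv300\delta\pmod{2q}$ and $\mu\equiv0\pmod{2k}$. The shear preserves $D$, $S$ and every $U\times\mathbb Z$, so it preserves (a) and (b).

### 2.3. Proof of (a)

Take a solution of (1) with values in $V$. Place a copy of $P$ at $\bar z+(x_z,0)$ for each $z$. Every interval $I+\bar z$ receives one copy of each bar of $P$, shifted right by an even amount at most $R$.

By the spacing of the bars, only the two dominoes of a single test could meet. For the test $(e,d)$, the second domino of copy $z$ meets the first domino of copy $z+e$ exactly when

$$|x_{z+e}-x_z-d|\le1.\tag{2}$$

This does not happen, since all three numbers are even and $d\notin A_e$.

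Within each interval the token is the rightmost bar, and all uncovered gaps have even length. Fill them with dominoes.

### 2.4. Proof of (b)

The *frame* of a copy of $\pm P$ is the image of $I$ under the map that places the copy. Modulo $2k$, the abscissas of the copy lie in its frame and occupy at least $q-C\ge k-2\delta$ residues. If two frames are at cyclic distance $\rho\le k$ modulo $2k$, the two copies together occupy at least $k+\rho-4\delta$ residues of $U$. Hence $\rho\le4\delta$.

Some maximal interval $J$ of $U$ has odd length. Every set $J+\bar z$ must contain a token. After a translation, and a half-turn if necessary, assume that $P$ itself is a copy and has its token in $J$.

Every frame now has the form $I+(x,0)+\bar z$ with $|x|\le4\delta$. We say that its copy is *at $z$*, with *offset $x$*. Since $U$ has at most $2\delta$ residues outside $I$, the interval $J$ lies within $2\delta$ of $I$. A token in $J+\bar z$ therefore belongs to a copy at $z$. Choose one copy at each $z$, taking $P$ at $0$, and call its offset $x_z$.

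Suppose the copy at $z$ is a translate of $P$ and the copy at $z+e$ is a translate of $-P$, where $e=(1,0)$ or $(0,1)$. The token of the latter contains

$$[a+x_z+9\delta,\ a+x_z+52\delta]+\bar z+\bar e,$$

so it meets a sentinel of the former. This is impossible. By induction, all chosen copies at points of $\mathbb N^2$ are translates of $P$.

Let $z,z+e\in\mathbb N^2$ with $e\in E$, and put $d'=x_{z+e}-x_z$. Then $|d'|\le8\delta<\lambda$. If $d'\le-g_e$, a guard of copy $z$ meets the token of copy $z+e$. Applying this also to $-e$ gives $|d'|<B$.

Suppose $d'\notin A_e$. Since $A_e\subset10\mathbb Z$, there is a test $(e,d)$ with $|d'-d|\le1$, and (2) gives an overlap. Thus (1) holds on $\mathbb N^2$, and Lemma 5 applies. This proves Proposition 4. ∎

## 3. Proof of Theorem 1

Let $r(x,y)=(-y,x)$. Let $G$ be the group of isometries $(v,h):z\mapsto hz+v$, where $v\in\mathbb Z^2$ and $h\in\{\pm1,\pm r\}$. We first encode Wang tilings as partitions of $G$, and then realize these partitions geometrically.

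### 3.1. Partitions of the group

**Proposition 6.** *From $\mathcal W$ one can compute finite sets $F,F_1,F_2\subset G$ for which the following are equivalent:*

- *$\mathcal W$ tiles the plane;*
- *$G$ is a disjoint union of sets $\gamma F$ with $\gamma\in G$;*
- *$G$ is a disjoint union of sets $\gamma F_1$ and $\gamma F_2$ with $\gamma\in G$ a translation.*

*Proof.* For $A\subset\mathbb Z^2$ and $g\subset G$, put $A+g=\{(a+v,h):a\in A,\ (v,h)\in g\}$. The sums that define $F,F_1,F_2$ below have no repetitions, because $S$ is disjoint from $S+(k,0)$ and $k>1$.

*Two sets.* Let

$$g'=\big(\{(0,0),(k,0)\}\times\{\pm1\}\big)\cup\big(\{(0,0),(k,1)\}\times\{\pm r\}\big),$$

and put $F_1=P+g'$, $F_2=D+g'$. Consider a family of translates of $P$ and $D$ that covers each $z$ exactly $w(z)$ times. The corresponding translates of $F_1,F_2$ partition $G$ exactly when

$$w(z)+w(z+(k,0))=w(z)+w(z+(k,1))=1\quad\text{for all }z.$$

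The indicator of $S$ is a solution. Every solution is the indicator of a set $U\times\mathbb Z$, where $U$ consists of $k$ residues modulo $2k$. Apply Proposition 4(a) and (b).

*One set.* Put $n=2qk$ and $\iota(x,y)=(x,ny)$. Define

$$Q=\iota P+rD,\qquad g=\big(\{(0,0),(k,k)\}\times\{\pm1\}\big)\cup\big(\{(k,0),(0,k)\}\times\{\pm r\}\big),\qquad F=Q+g.$$

Left multiplication by $r$ translates $g$ by $(-k,0)$. So the sets $\gamma F$ are exactly the sets $Q'+g$, where $Q'$ is a translate of $\pm Q$ or $\pm rQ$. A family of them partitions $G$ exactly when the covering multiplicity $w$ of the sets $Q'$ satisfies

$$w(z)+w(z+(k,k))=w(z+(k,0))+w(z+(0,k))=1\quad\text{for all }z.\tag{3}$$

Suppose $\mathcal W$ tiles the plane. Put $Y'=Y+\{(2qj,0):j\in[k]\}$. Its abscissas represent each residue modulo $n$ once. Since $r\iota(x,y)=(-ny,x)$, we have a direct sum

$$S=\iota S\oplus r\iota Y'.$$

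By Proposition 4(a), translates of $\iota P\oplus r\iota Y'$ and $D\oplus r\iota Y'$ tile $S$. The first of these sets is tiled by translates of $Q$, because $D$ tiles $Y'$. The second is tiled by translates of $\pm rQ$, because $\pm P$ tile $Y'$. Finally, the indicator of $S$ satisfies (3).

Conversely, suppose a family satisfies (3). Then $w$ takes values in $\{0,1\}$ and is $2k\mathbb Z^2$-periodic. For every $z$, the number

$$\big(w(z)+w(z+(k,0))\big)+\big(w(z)+w(z+(0,k))\big)=2w(z)+1$$

is odd. Sum this over the $k^2$ points of $[k]^2$. The result is odd, and it is a sum of $k$ row sums and $k$ column sums, each taken over one period. So some row or column has odd sum.

After a quarter-turn we may assume that it is row $y$. The sums of rows $y$ and $y+k$ add up to $2k$, so we may also assume that its sum is at most $k$. Let $U$ be the support of this row. All rows in $y+n\mathbb Z$ have the same support.

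A translate of $\pm Q$ meets the union of these rows in a translate of $\pm\iota P$, or not at all. A translate of $\pm rQ$ is a disjoint union of horizontal dominoes. Therefore $P,-P,D$ tile $U\times\mathbb Z$, and Proposition 4(b) applies. ∎

### 3.2. A connected, rigid fundamental domain

The construction uses the fact that two diagonal chains of cells can cross at a vertex.

**Lemma 7.** *Given a finite set $\Phi\subset G$, one can compute an integer $M$ and a connected finite union $\Delta$ of squares of the grid $\frac1M\mathbb Z^2$ such that:*

*(a) the sets $\gamma\Delta$, $\gamma\in G$, tile the plane;*

*(b) $\Delta$ meets $f\Delta$ for every $f\in\Phi$;*

*(c) if $\gamma_i$ are arbitrary isometries and the sets $\gamma_i\Delta$ tile the plane, then the $\gamma_i$ list a coset $\gamma G$ without repetition.*

*Proof.* The quarter-turns $s_1,s_2$ about $(0,0)$ and $(\frac12,\frac12)$ generate $G$. Add them to $\Phi$.

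*A skeleton.* For each $f\in\Phi\setminus\{1\}$, choose two segments $\sigma,\sigma'$ of slope $\pm1$ such that $\sigma$ crosses $f\sigma'$ transversally. Add further segments of slope $\pm1$ until the union $\Gamma$ is connected through transversal crossings. Keep all segments shorter than $1$.

Each segment lies on a line $x\pm y=c$, and an element of $G$ changes $c$ to $\pm c$ modulo $1$. Perturb the segments, preserving the crossings, so that their endpoints are rational and all the numbers $\pm c$ are distinct modulo $1$. Then no two $G$-images of the segments overlap in positive length.

Magnify the picture by a multiple $M$ of $80$, chosen so that $\Gamma$ becomes a subgraph of the diagonal grid formed by the lines $x\pm y\in40\mathbb Z$. All rotation centres of $G$ are vertices of this grid. So $G$ acts freely on its edges and faces.

The edges of $\Gamma$ lie in distinct orbits. Extend $\Gamma$ to a connected subgraph with exactly one edge from each orbit. This can be done greedily: if an orbit is missing, some missing edge touches $G\Gamma$, and an image of that edge touches $\Gamma$.

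*The domain.* Call a cell a *track cell* if its centre lies on the diagonal grid. Each track cell belongs to exactly one edge. The other cells of each face form an edge-connected *diamond*. Let $\Delta_0$ consist of the track cells of $\Gamma$ and one diamond bordering $\Gamma$ from each orbit. It is connected and satisfies (a) and (b).

We specify two of these choices. For $j=1,2$, let $O_j$ be a diamond at the chosen crossing of $\Gamma$ with $s_j\Gamma$. It borders both graphs. For large $M$, the diamonds $O_1,O_2$ lie in different orbits. Choose $s_j^{-1}O_j$ as the representative of its orbit.

Take two noncongruent pentominoes $Z_1,Z_2$, each without symmetry. Place $Z_j$ near the centre of $O_j$. Join an extreme corner of $Z_j$ to the bordering edge of $\Gamma$ by a diagonal chain of cells perpendicular to that edge. Add the pentomino and its chain to $\Delta_0$, and remove their images under $s_j^{-1}$.

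The result $\Delta$ is still connected and satisfies (a) and (b). Apart from $Z_1$ and $Z_2$, each of its edge-connected components either has at most four cells or contains most of a diamond.

*Rigidity.* Suppose $\gamma\Delta$ occurs in a tiling, and consider its hole $\gamma s_j^{-1}Z_j$. The copy $\gamma\Delta$ contains the boundary of the hole and surrounds it except at one convex corner $p$.

Let $\gamma'\Delta$ meet the interior of the hole. Each of its cells lies inside or outside the hole, and both kinds occur. By connectedness, an inside cell touches an outside cell. They can touch only at $p$, so the inside cell fills the right angle of the hole at $p$. At most one copy can do this.

The hole is therefore an entire edge-connected component of $\gamma'\Delta$, necessarily $\gamma'Z_j$. As $Z_j$ has no symmetry, $\gamma'=\gamma s_j^{-1}$. Both generators have finite order, so every placement in $\gamma G$ occurs. These placements already tile the plane, which proves (c). All choices above are effective. ∎

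To prove Theorem 1, apply the lemma with $\Phi=F^{-1}F\cup F_1^{-1}F_1\cup F_2^{-1}F_2$. Let $T,T_1,T_2$ be $F\Delta,F_1\Delta,F_2\Delta$, magnified by $M$. They are connected by (b).

By (a), the partitions in Proposition 6 give the required grid tilings. Conversely, split any tiling by $T$, or any translational tiling by $T_1,T_2$, into copies of $\Delta$. Move one tile to its standard position. By (c), the placements then give the corresponding partition of $G$. ∎

## 4. Binary crosswords

We turn to Theorem 2. The tile will encode an array of signs. Its vertical copies will check the rows and its horizontal copies will check the negated columns. Since all copies are congruent, both checks must use the same rule, and that rule must be invariant under reversal.

A *pattern* is a function $\omega$ from a finite interval containing $0$ to $\{\pm1\}$. It *occurs at $i$* in a sequence $s:I\to\{\pm1\}$ if $i+\operatorname{dom}\omega\subset I$ and $s(i+j)=\omega(j)$ for all $j\in\operatorname{dom}\omega$.

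Given a finite set $\mathcal L$ of patterns, call $s$ *good* if some member of $\mathcal L$ occurs at every $i\in I$. A *crossword* is a sign array on $I\times J$, where $I,J$ are nonempty initial intervals of $\mathbb N$, whose rows and negated columns are all good.

**Proposition 8.** *From $\mathcal W$ one can compute a reversal-closed $\mathcal L$ with the following properties. A finite crossword exists if and only if $\mathcal W$ has a doubly periodic tiling. A crossword on $\mathbb N^2$ exists if and only if $\mathcal W$ tiles the plane.*

We use a block code. Let $M_t$, $t\in\Sigma$, be $c\times c$ sign matrices, with $c$ even. A *line* is a row or column of one of these matrices, together with a direction. A line *spells* its sequence of entries if it is a row, and the negated sequence if it is a column. A *segment* is a consecutive part of a line. An *oriented copy* of $M_t$ is its image under a symmetry of the square, negated if the symmetry exchanges the axes.

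**Lemma 9.** *For any finite $\Sigma$ one can compute matrices $M_t$ such that:*

*(a) distinct segments of length $c/2$ spell distinct words;*

*(b) if every row and every negated column of a $c\times c$ sign matrix is spelled by a line, then the matrix is an oriented copy of some $M_t$.*

*Proof.* Both properties are decidable, so it suffices to prove existence. Choose all entries independently and uniformly, and let $c\to\infty$. Put $j=\lfloor\frac14\log_2c\rfloor$ and $K=\lceil\log^2c\rceil$. Two statements hold with probability tending to $1$.

**(R1)** For any $i\le j$ distinct segments of common length $\ell\in\{c/2,c\}$, each of the $2^i$ sign vectors appears at $2^{-i}\ell\pm c^{2/3}$ positions.

Two distinct segments use the same entry at the same position at most once. So the expected count is $2^{-i}\ell+O(j^2)$. The count depends on at most $jc$ entries, each of which changes it by at most $j$. The bounded differences inequality gives failure probability $\exp(-\Omega(c^{1/3}/j^3))$, and there are only $c^{O(j)}$ choices. In particular, (a) holds.

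For the second statement, suppose some rows and columns of a $c\times c$ square are labelled by lines. A crossing of a labelled row and a labelled column receives two entries of the matrices $M_t$: an entry $\lambda$ from the row label and an entry $\mu$ from the column label. Call the crossing a *coincidence* if $\lambda$ and $\mu$ are the same position of the same matrix. Call the labelling *consistent* if the two labels spell opposite signs at every crossing.

**(R2)** No consistent labelling of $K$ rows and $K$ columns has $K^2$ distinct entries $\lambda$ and at least $K^2/10$ noncoincidences.

For such a labelling, the consistency equations form a graph on entries with at least $K^2/10$ nonisolated vertices. A spanning forest gives at least $K^2/20$ independent equations. The union bound is $(4c^2|\Sigma|)^{2K}2^{-K^2/20}=o(1)$.

Fix matrices satisfying (R1) and (R2). Let $A$ be a matrix as in (b), and label its rows and columns accordingly.

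If the rows have at least $i\le j$ distinct labels, (R1) shows that the columns have at least $2^i$, and conversely. So both have at least $j$ distinct labels. Rows with the same label agree on $j$ differently labelled columns. By (R1), each label is therefore used by $O(c^{3/4})$ rows.

Sample $K$ rows and $K$ columns at random. Two lines share at most one entry unless they are equal or mutually reversed. So the $K^2$ entries $\lambda$ are distinct with probability $1-o(1)$. By (R2), at most a fraction $1/10+o(1)$ of all crossings are noncoincidences. Some row therefore has at least $0.8c$ coincidences.

Let the label of this row lie in $M_t$. At each of its coincidences, consistency forces the column label to be the perpendicular line of $M_t$ through that entry. Since $c$ is even, the position of the row determines the direction of this line. Hence at least $0.8c$ columns of $A$ equal the corresponding columns of one oriented copy $A'$ of $M_t$.

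Each row of $A$ now agrees with the corresponding row of $A'$ in at least $0.8c$ places. Distinct lines agree in $(\frac12+o(1))c$ places, by (R1). Thus $A=A'$. ∎

*Proof of Proposition 8.* A letter of $\Sigma$ consists of a tile of $\mathcal W$, two colours $p,p'$, and a set of *flagged* sides. A flagged west or east side must have colour $p$. A flagged south or north side must have colour $p'$.

Two letters match horizontally if their facing sides are unflagged and equally coloured, and they agree in $p$ and in their south and north flags. Vertical matching is analogous, with $p'$ and the west and east flags.

Take the matrices of Lemma 9. A *continuation* of a line of $M_t$ across one of its ends is the line with the same position and direction in some $M_{t'}$, where $t'$ matches $t$ across that side. Let $\mathcal L$ consist of the words spelled by $\ell_-\ell\ell_+$, with the origin anywhere in the line $\ell$. Here $\ell_\pm$ is empty if the corresponding end of $\ell$ is flagged, and is a continuation of $\ell$ otherwise. This set is closed under reversal.

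A doubly periodic Wang tiling gives a matching rectangle of letters whose outer sides are flagged. Any Wang tiling gives a matching quadrant of letters whose outer sides are flagged. Replacing letters by their matrices gives the required crosswords.

Conversely, a good sequence on an initial interval of $\mathbb N$ begins with a line whose first end is flagged. Moreover, whenever a line occurs in it and ends at an unflagged side, a continuation follows. To see this, apply goodness at a middle position of the line. The resulting line overlaps the given one in at least $c/2$ places, so the two coincide by Lemma 9(a).

Given a crossword, Lemma 9(b) shows that its corner block is an oriented copy of some $M_t$. Move along the bottom boundary until a flagged side is reached, if there is one. The rows of each new block are continuations, and its columns are initial lines. So the block is an oriented copy of a matching letter, in the same orientation. Do the same along the left boundary.

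Flags are preserved by matching. Induction therefore extends the conclusion to every block in the rectangle, possibly infinite, spanned by these two runs. In each direction in which this rectangle is finite, its opposite Wang colours agree because of $p$ or $p'$. It can be repeated in that direction.

Hence $\mathcal W$ tiles a quadrant, and so the plane. If the crossword is finite, we obtain a doubly periodic tiling. ∎

## 5. Checking a sequence with trominoes

Let $L=\{(0,0),(1,0),(0,1)\}$. Translates of $\pm L$ have *type $+$*, and their mirror images in a coordinate axis have *type $-$*. A region whose cells are coloured by signs is *tileable* if it can be partitioned into monochromatic trominoes, each of type equal to its colour.

The rectangles $2\times3$ and $3\times2$ can be tiled by either type. So can every rectangle with one side $6$ and the other at least $2$.

For $\beta:[w]\times[b]\to\{\pm1\}$ and $s:I\to\{\pm1\}$, define a coloured strip by

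$$(s\otimes\beta)(wi+x,y)=s(i)\beta(x,y).$$

**Proposition 10.** *From a finite set $\mathcal L$ of patterns one can compute $\beta$ such that, for every interval $I\subset\mathbb Z$ and every $s:I\to\{\pm1\}$, the strip $s\otimes\beta$ is tileable if and only if $s$ is good.*

*Proof.* A pattern occurs exactly when its left and right halves, both including $0$, occur. By distributivity, goodness is a finite conjunction of conditions of the form "at every $i$, some member of $\mathcal C$ occurs". Here $\mathcal C$ consists of one-sided patterns, meaning that $0$ is an endpoint of the domain.

For each such $\mathcal C$ we construct a band that is tileable exactly when

$$\text{for every }i\in I:\quad s(i)=+1,\ \text{ or }\ \omega\text{ or }-\omega\text{ occurs at }i\text{ for some }\omega\in\mathcal C.\tag{4}$$

This suffices. Take the band for $\{\omega\in\mathcal C:\omega(0)=-1\}$ and the negative of the band for $\{\omega\in\mathcal C:\omega(0)=+1\}$. Together they require that a member of $\mathcal C$ occur at every $i$. We give all bands the same width and stack them. The obstruction found below lies in the interior of a band, so stacking cannot remove it.

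**The network.** A *box* is a $6\times6$ square of cells. Index boxes by $\mathbb Z^2$. Let $W$ be a large multiple of $8$, and let *block $m$* consist of the box columns in $[(m-\frac12)W,(m+\frac12)W)$. The network has three parts.

- For each $\omega\in\mathcal C$, a *wire* runs straight from $(0,y_\omega)$ to $(x_\omega,y_\omega)$, then to $(x_\omega,-y_\omega)$, then to $(0,-y_\omega)$. Here $x_\omega$ is within $W/8$ of $mW$, where $m$ is the far endpoint of $\operatorname{dom}\omega$. On each side of column $0$ the wires are strictly nested, and $|x_\omega|$ and $y_\omega$ are positive multiples of $8$.
- The *short wire* consists of the boxes $(1,3)$, $(2,2)$, $(3,2),(3,1),\dots,(3,-2)$, $(2,-2)$, $(1,-2)$.
- The *spine* consists of the boxes $(0,y)$ with $0<|y|\le h$, where $h$ is the maximum of $3$ and all $y_\omega$.

The box $(0,0)$ is the *plug*. It is not part of the network.

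To separate the network from its horizontal translates, put $H=2h+8$ and take $W>8H$. Define $\eta(0)=0$, and let $\eta(x+1)-\eta(x)$ be $1$ if $x\bmod W\in[W/4,W/4+H)$ and $0$ otherwise. Replace each network box $(x,y)$ by

$$\{x\}\times[y+\eta(x),\ y+\eta(x+1)].$$

The wires now climb $H$ boxes per block, and still cross block boundaries horizontally. Their translates by multiples of $(W,0)$ are more than three boxes apart.

**The colouring.** Colour all network boxes in block $0$ with $+$. Colour the part of the wire of $\omega$ in block $m$ with $\omega(0)\omega(m)$. Extend periodically under $(W,0)$. Give every other box the colour opposite to an edge-adjacent network box in the same block, or $-$ if there is none. The spacing makes this unambiguous.

Then make three changes in each period:

1. Recolour the lower left $2\times2$ square of the plug with $+$.
2. Recolour the lower left $2\times2$ square of box $(0,1)$ with $-$.
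3. Recolour the bottom row of cells of box $(2,3)$ with $+$.

The third change joins box $(1,3)$ to the rest of the short wire across a single unit edge, the *valve*. Exactly two monochromatic trominoes cross this edge, and both have type $+$.

The band is one block of this colouring, cut off above and below with a margin around the network. In the strip, the colours of block $i$ are multiplied by $s(i)$. In the network based at $i$, the wire of $\omega$ is then contained in the strip and monochromatic exactly when $\omega$ or $-\omega$ occurs at $i$.

**Necessity of (4).** Suppose (4) fails at $i$. The network based at $i$ has colour $-$ at its valve, so no permitted tromino crosses the valve.

Let $X$ be the set of cells reachable from the top of its spine by edge steps between equal colours, without crossing the valve. The surrounding colours confine $X$ to the network. Each long wire is interrupted at a block boundary, so $X$ does not reach the lower spine.

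Thus $X$ is a finite union of boxes with one $2\times2$ square removed. Its area is not divisible by $3$. Every permitted tromino that meets $X$ lies in $X$, so the strip is not tileable.

**Sufficiency of (4).** For each $i$, choose a directed cycle that runs up the spine through the plug and returns along a wire. Use the short wire if $s(i)=+1$, and a monochromatic long wire otherwise. These cycles are disjoint.

Divide each box into nine $2\times2$ squares, indexed by $[3]^2$. For each step of a cycle from a box $A$ to an edge-adjacent box $A'$, transfer squares as follows.

- On a step right or up, $A$ takes square $(0,0)$ of $A'$.
- On a step left, $A'$ takes squares $(0,1),(0,2)$ of $A$.
- On a step down, $A'$ takes squares $(1,0),(2,0)$ of $A$.

The steps into and out of the plug transfer exactly the two recoloured squares. So every deformed box is monochromatic.

Away from the valve, every deformed box splits into straight triples of squares, that is, into $2\times6$ or $6\times2$ rectangles. The table gives six cases. The other six follow by transposition.

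| Enters from | Leaves to | Loses | Gains | Triples |
|---|---|---|---|---|
| left | right | (0,0) | (3,0) | three horizontal |
| left | top | (0,0) | (0,3) | three vertical |
| left | bottom | (0,0), (1,0), (2,0) | none | two horizontal |
| right | left | (0,1), (0,2) | (3,1), (3,2) | three horizontal |
| right | top | none | (3,1), (3,2), (0,3) | $\{0\}\times[1,3]$ and three horizontal |
| right | bottom | (1,0), (2,0) | (3,1), (3,2) | $\{0\}\times[0,2]$ and two horizontal |

If the short wire is used, its colour is $+$. Box $(1,3)$ loses its lower left square. Box $(2,2)$ gains the recoloured row above it and a square on its right. Remove the top $6\times4$ rectangle of box $(1,3)$. What remains of the two boxes is tiled as follows, with one letter per cell.

```
a a a v
a a a v v b b b c c
        p b b b c c
        p p q q c c
        d d d q u u
        d d d e e u
        d d d e e f f f
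        d d d e e f f f
```

The pieces `v`, `p`, `q`, `u` are trominoes of type $+$. The other pieces are tileable rectangles.

The rest of the strip splits into monochromatic rectangles of sizes $6\times6$, $6\times5$ and $6\times7$. These are tileable too. ∎

## 6. Proof of Theorem 2

Take $\mathcal L$ from Proposition 8 and $\beta$ from Proposition 10. Let $w$ and $b$ be twice the width and height of $\beta$. Define $\alpha:[w]\times[b]\to\{\pm1\}$ by

$$\alpha(2i,2j)=\beta(i,j),\qquad \alpha(w-1-i,j)=\alpha(i,b-1-j)=-\alpha(i,j).\tag{5}$$

A *doubled tromino* is a translate of a tromino whose coordinates have been multiplied by $2$. It has the same type as that tromino, and it lies in one parity class of $\mathbb Z^2$.

Each parity class of $s\otimes\alpha$ is obtained from $s\otimes\beta$, or from the strip of the reversed sequence, by reflections in coordinate axes, each accompanied by negation of the colours. This operation preserves tileability, and $\mathcal L$ is closed under reversal. Therefore:

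> **(∗)** The strip $s\otimes\alpha$ splits into monochromatic doubled trominoes, each of type equal to its colour, if and only if $s$ is good.

### 6.1. The tile

A *site* is a $41\times41$ square of cells, indexed by $(u,v)\in[-20,20]^2$. Write $*$ for transposition, and put

$$E=\{|u|<|v|\},\qquad X=\{|u|=|v|\}.$$

Choose a pentomino without symmetry that lies, together with all cells touching it, in $\{0<u<v\}$. Let $Z$ be the union of its four images under $(u,v)\mapsto(\pm u,\pm v)$. Define the *half-sites*

$$K_-=(E\setminus Z)\cup Z^*,\qquad K_+=K_-\cup X.$$

Both are invariant under reflection in either axis. Each has four pentomino holes and four pentomino islands. The sets $K_\sigma$ and $K_\tau^*$ partition the site exactly when $\sigma=-\tau$.

From now on, measure translations in sites. For a sign $\sigma$, define the *piece*

$$B^\sigma=\bigcup_{(i,j)\in[w]\times[b]}\big(K_{\sigma\alpha(i,j)}+(j,bi)\big).$$

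The tile is the union of three pieces, which occupy disjoint sets of sites:

$$T=B^++\{(0,0),\,(2b,0),\,(0,2)\}.$$

Call a copy *vertical* if its linear part preserves each coordinate axis, and *horizontal* if it exchanges them. By (5), reflection in either axis turns $B^\sigma$ into a translate of $B^{-\sigma}$. So three pieces at positions of the form $(bi,j)$ are the pieces of a vertical copy of $T$ exactly when they have a common sign $\sigma$ and their indices $(i,j)$ form a doubled tromino of type $\sigma$. Horizontal copies are the transposes of vertical ones.

### 6.2. The sites are forced

Consider a tiling of a quadrant by arbitrary congruent copies of $T$. Every component of the interior of $T$ has area at least $5$, with equality only for islands. The boundary of a hole belongs to its own tile. Hence each hole is filled by exactly one island of another copy.

The pentomino has no symmetry. So the half-site containing this island occupies the same square as the half-site containing the hole, with the axes exchanged.

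These two half-sites cannot both contain $X$. They cannot both omit it either, since the central cell would then be an enclosed gap of area $1$. Thus they partition their square.

These squares tile the quadrant. By induction from the corner, they form the standard grid. Each site is therefore shared by one vertical piece and one horizontal piece.

### 6.3. Each block carries one sign

The sites of the vertical pieces give a tiling of $\mathbb N^2$ by translates of $[b]\times b[w]$. There is only one such tiling, since its generating function is determined by division of formal power series. The same holds for the horizontal pieces.

Put $N=bw$. In each $N\times N$ block of sites, the vertical pieces are therefore at the relative positions $(bi,j)$, and the horizontal pieces at $(j',bi')$. Here $(i,j)$ and $(i',j')$ range over $[w]\times[b]$.

Let their signs be $\sigma(i,j)$ and $\tau(i',j')$. These two pieces share the site $(bi+j',\,bi'+j)$. They partition it exactly when

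$$\sigma(i,j)\,\alpha(i',j')=-\tau(i',j')\,\alpha(i,j).$$

This holds for all pairs of indices if and only if there is a single sign $s$ with

$$\sigma=s\alpha,\qquad\tau=-s\alpha.\tag{6}$$

Thus each block $(m,n)$ carries a sign $s(m,n)$. Conversely, any array of signs gives, through (6), a tiling of the corresponding blocks by pieces.

### 6.4. Grouping the pieces

Vertical pieces in different rows of blocks have positions whose ordinates differ by at least $N-b+1>2$. They cannot belong to the same copy of $T$.

Within block row $n$, the signs of the vertical pieces form the strip $s(\cdot,n)\otimes\alpha$. By (∗), these pieces can be grouped into copies of $T$ exactly when $s(\cdot,n)$ is good. Likewise, the horizontal pieces in block column $m$ can be grouped exactly when $-s(m,\cdot)$ is good.

Hence $T$ tiles a quadrant if and only if there is a crossword on $\mathbb N^2$. In the same way, a finite crossword gives a tiling of a rectangle.

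Finally, suppose $T$ tiles a rectangle, and repeat this tiling to fill a quadrant. The pieces must be in the positions found in Section 6.3. Both sides of the rectangle are then multiples of $N$ sites, since otherwise a piece would cross its boundary. The signs of its blocks form a finite crossword.

Proposition 8 now gives both assertions of Theorem 2. ∎

## References

1. R. Berger, *The undecidability of the domino problem*, Mem. Amer. Math. Soc. 66 (1966).
2. S. Bhattacharya, *Periodicity and decidability of tilings of $\mathbb Z^2$*, Amer. J. Math. 142 (2020), 255–266.
3. E. D. Demaine and S. Langerman, *Tiling with three polygons is undecidable*, SoCG 2025.
4. E. D. Demaine and S. Langerman, *Tiling 3D space by (translates of) a single polycube is undecidable*, arXiv:2610.12392.
5. S. Fenner, *The complexity of some regex crossword problems*, preprint, 2014.
6. S. W. Golomb, *Tiling with sets of polyominoes*, J. Combin. Theory 9 (1970), 60–71.
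7. R. Greenfeld and T. Tao, *Undecidable translational tilings with only two tiles, or one nonabelian tile*, arXiv:2108.07902.
8. R. Greenfeld and T. Tao, *Undecidability of translational monotilings*, arXiv:2309.09504.
9. Yu. Gurevich and I. Koryakov, *A remark on Berger's paper on the domino problem*, Siberian Math. J. 13 (1972), 319–321.
10. Y. Kim, *Undecidability of tiling the plane with a set of 5 polyominoes*, arXiv:2508.10067.
11. Y. Kim, *Undecidability of translational tiling with 2 polycubes*, preprint, 2025.
12. MIT–ULB CompGeom Group, *Undecidability of tiling with a tromino*, arXiv:2509.07906.
13. C. Moore and J. M. Robson, *Hard tiling problems with simple tiles*, Discrete Comput. Geom. 26 (2001), 573–590.
14. N. Ollinger, *Tiling the plane with a fixed number of polyominoes*, LATA 2009.
15. J. Socolar and J. Taylor, *An aperiodic hexagonal tile*, J. Combin. Theory Ser. A 118 (2011), 2207–2231.
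16. J. Stade, *Two tiling is undecidable*, arXiv:2506.11628.
17. J. Yang, *Rectangular tileability and complementary tileability are undecidable*, European J. Combin. 41 (2014), 20–34.
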